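\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\hM}{\widehat M}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}
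\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Recovery of simple Lorentzian geometry]{Global Recovery of Simple Lorentzian Geometry from the Hyperbolic Dirichlet-to-Neumann Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Lorentzian Calder\'on problem for simple spacetimes of dimension $1+n\geq3$. Simplicity means that the boundary is strictly null-convex and that null geodesics are not trapped and have no cut points. We prove that the lateral Dirichlet-to-Neumann map of a scalar wave operator then determines the conformal class of the metric and all lower-order terms, up to the natural gauge, among all smooth competitors. The time dependence is arbitrary. We assume no analyticity, symmetry, smallness, curvature bound or convex foliation, and the medium is not known at any time. No unique continuation across timelike surfaces is used. A finite-time version also holds. For $c^{-2}\partial_t^2-\Delta_h$ with $n\geq3$, it recovers the metric $h(x)$ and a general nonseparable wave speed $c(t,x)$.
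\end{abstract}

\maketitle

\section{Introduction and main result}

Let $N$ be a smooth compact connected manifold of dimension $n\geq2$ with nonempty boundary $\Gamma$. A \emph{Lorentzian cylinder} is the manifold $M=\R\times N$ with a smooth metric
\begin{equation}\label{eq:metric}
g=-c(t,x)^2\,\mathrm dt^2+h_t(x),
\end{equation}
where $c>0$ and $h_t$ is any family of Riemannian metrics on $N$. We write $\Sigma=\R\times\Gamma$ for its boundary and $\nu$ for the outward unit normal. A \emph{wave operator} on $(M,g)$ is an operator
\[
P=\Box_g+X+V,\qquad \Box_g=-\operatorname{div}_g\nabla_g,
\]
with a smooth complex vector field $X$ and a smooth complex function $V$. For $f\in C_c^\infty(\Sigma)$, let $u$ solve
\[
Pu=0\ \text{ in }M,\qquad u|_\Sigma=f,\qquad u=0\ \text{ for }t\ll0 .
\]
The Dirichlet-to-Neumann map is $\Lambda_Pf=\partial_\nu u|_\Sigma$. The Lorentzian Calder\'on problem asks whether $\Lambda_P$ determines $P$.

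When two cylinders are compared, their spatial boundaries are identified by a fixed diffeomorphism. We call $P_1$ and $P_2$ \emph{gauge equivalent} if there are a diffeomorphism $\Phi:M_1\to M_2$ and smooth functions $\kappa>0$ and $w\neq0$ such that
\begin{equation}\label{eq:gauge}
\begin{gathered}
\Phi^*g_2=\kappa^2g_1,\qquad \Phi^*P_2=\kappa^{-2}w^{-1}P_1w,\\
\Phi=\operatorname{Id},\quad \kappa=w=1,\quad\partial_\nu w=0\qquad\text{on }\Sigma .
\end{gathered}
\end{equation}
In that case $u\mapsto w\,\Phi^*u$ maps forward solutions to forward solutions with the same Cauchy data on $\Sigma$. Gauge equivalent operators therefore have the same map.

\subsection{Main theorem}

Our only geometric hypothesis is the null analogue of Riemannian simplicity.

\begin{definition}
A Lorentzian cylinder is \emph{simple} if the following hold.
\begin{enumerate}
\item[(S1)] $g(\nabla_v\nu,v)>0$ for every nonzero null vector $v$ tangent to $\Sigma$.
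\item[(S2)] Every null geodesic reaches $\Sigma$ in both time directions.
\item[(S3)] No null geodesic of $M$ contains a pair of conjugate points, and no two distinct points are joined by two different null geodesics of $M$.
\end{enumerate}
\end{definition}

These conditions depend only on the conformal class. For $g=-\mathrm dt^2+h(x)$ they say that $(N,h)$ is a simple Riemannian manifold.

\begin{theorem}\label{thm:main}
Let $P_1$ and $P_2$ be wave operators on Lorentzian cylinders $(M_1,g_1)$ and $(M_2,g_2)$ of dimension $1+n\geq3$. Assume that $(M_1,g_1)$ is simple. Then $\Lambda_{P_1}=\Lambda_{P_2}$ if and only if $P_1$ and $P_2$ are gauge equivalent.
\end{theorem}

We say that the two maps \emph{agree on} an open interval $I$ if $\Lambda_{P_1}f=\Lambda_{P_2}f$ on $I\times\Gamma$ for all $f\in C_c^\infty(I\times\Gamma)$.

\begin{theorem}\label{thm:finite}
Let both cylinders be simple, and suppose that $t$ varies by at most $\ell$ along each of their null geodesics. If $T>4\ell$ and $\Lambda_{P_1}$, $\Lambda_{P_2}$ agree on $(0,T)$, then \eqref{eq:gauge} holds on $(2\ell,T-2\ell)\times N_1$, with $\Phi$ a diffeomorphism onto an open subset of $M_2$.
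\end{theorem}

The gauge can be identified completely in the three standard cases.

\begin{corollary}\label{cor:main}
Let $(M_1,g_1)$ be simple.
\begin{enumerate}
\item[(i)] \emph{Metrics.} The space
\[
\mathcal I=\{v\in C^\infty(M_1):\ \Box_{g_1}v=0,\ v|_\Sigma=\partial_\nu v|_\Sigma=0\}
\]
is finite dimensional. One has $\Lambda_{\Box_{g_1}}=\Lambda_{\Box_{g_2}}$ if and only if
\[
\Phi^*g_2=(1+v)^{4/(n-1)}g_1
\]
for a diffeomorphism $\Phi$ fixing $\Sigma$ and some $v\in\mathcal I$ with $v>-1$. Thus the conformal class is always determined, and the metric is determined up to isometry when $\mathcal I=0$.

\item[(ii)] \emph{Lower-order terms.} If $P_j=\Box_{g_1}+X_j+V_j$ and $\Lambda_{P_1}=\Lambda_{P_2}$, then $P_2=w^{-1}P_1w$ with $w|_\Sigma=1$. If also $X_1=X_2$, then $V_1=V_2$.

\item[(iii)] \emph{Wave speeds.} Let $n\geq3$ and $P_j=c_j(t,x)^{-2}\partial_t^2-\Delta_{h_j}$, with $h_j$ independent of $t$. If $\Lambda_{P_1}=\Lambda_{P_2}$, there is a diffeomorphism $\Psi:N_1\to N_2$ fixing $\Gamma$ such that
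\[
\Psi^*h_2=h_1,\qquad c_2(t,\Psi(x))=c_1(t,x).
\]
Under the hypotheses of Theorem~\ref{thm:finite}, the same holds for $2\ell<t<T-2\ell$.
\end{enumerate}
\end{corollary}

\begin{remark}
The theorems use the full lateral boundary. They do not cover null conjugate points or trapping, and we do not claim that the margin $2\ell$ is optimal. Some geometric hypothesis is necessary, by the counterexamples in \cite{OS}.
\end{remark}

\subsection{Motivation and related results}

For time-independent coefficients the problem is solved by the boundary control method \cite{Bel,BK}, which rests on Tataru's unique continuation theorem \cite{Tat}. The method extends to coefficients analytic in time \cite{Esk}. For smooth coefficients that unique continuation is false \cite{Ali,AB}. Chen, Jiang, Liu and Tao \cite{CJLT} recovered $h$ and a separable speed $c=a(x)b(t)$ by a transmutation to the stationary problem. Their paper is our starting point. Corollary~\ref{cor:main}(iii) removes separability when the geometry is simple.

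High-frequency methods give boundary jets, the lens relation and light ray transforms \cite{SY}. These transforms have been inverted only for special known metrics, such as product metrics \cite{FIKO}. Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recovered a potential on a known metric without symmetry, and Gomes and Oksanen \cite{GO} treated connections. Besides the absence of null cut points, these works assume a curvature bound, up to a small perturbation, and a condition on the spacelike exponential map. Those hypotheses give unique continuation in the exterior of a double null cone.

For an unknown smooth metric, the strongest result we know is due to Oksanen, Rakesh and Salo \cite{ORS2}, following \cite{ORS1}. There both metrics are Minkowski outside a compact set. One of them is close to Minkowski or, more generally, satisfies directional simplicity and spanning conditions. Filippas and Oksanen \cite{FO} recovered compactly supported potentials on a known metric with a null cone foliation. These papers need far fewer measurements than we do, but the weighted estimates in \cite{ORS2,FO} require the two media to coincide outside a compact set. In Theorem~\ref{thm:main} the metric and the lower-order terms are unknown at all times, and the curvature is unrestricted.

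The proof transplants a wave emitted by a point of the second cylinder into the first. On the boundary this wave vanishes outside a double cone. Without unique continuation, we cannot conclude that it focuses at a point. We show instead that such waves of bounded order form a finite-dimensional space. Applied in the other variable, the same fact bounds the rank of the transplanted kernel over the region already recovered. At the edge of that region we then count truncated Taylor families of such waves in two ways. The two counts are compatible only if the transplanted wave is a point source modulo a smooth function.

Several ingredients have precedents. Detecting point sources by vanishing outside a double cone is the idea of \cite{AFO1}. Our basic identity is a curved version of the Newton--Marchenko equation \cite{New,RCD}, built from spherical progressing waves like those in \cite{FO}. Arrival times serve as coordinates in \cite{KLU,ORS2}, and simplicity is read off from the data in \cite{ORS1,ORS2}. A mixed Green kernel and a touching ball organize the recent work \cite{OAI} on the elliptic problem, where unique continuation is available. Absorbing a quadratic error by interpolation is familiar from \cite{SU}. The rank bound and the dimension count in Sections~\ref{sec:rank} and~\ref{sec:continuation} appear to be new.

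\subsection{Organization of the paper}

Section~\ref{sec:exterior} attaches a common exterior to the two cylinders and constructs the transplantation. Section~\ref{sec:marchenko} derives the Marchenko identity and its consequences. Section~\ref{sec:rank} proves the rank bound, and Section~\ref{sec:continuation} contains the dimension count. Section~\ref{sec:end} proves the two theorems and the corollary.

\section{Reduction to a common exterior region}\label{sec:exterior}

We first replace the boundary measurements by measurements in an open exterior region. There we can compare light cones and pair solutions of the two equations, up to finite-dimensional errors.

\subsection{Boundary determination}

The following is the usual symbol computation \cite{LU,SY}, in the form that we need.

\begin{lemma}\label{lem:jets}
Suppose that the two maps agree on $I$. There are functions $\kappa_j>0$ and $w_j\neq0$, equal to one on $\Sigma$, with the following properties on $I\times\Gamma$. First, $\partial_\nu w_1=\partial_\nu w_2$. Second, the operators $\kappa_j^{-2}w_j^{-1}P_jw_j$ agree to infinite order in the boundary normal coordinates of $\kappa_j^2g_j$.
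\end{lemma}

\begin{proof}
Write $g=\mathrm dr^2+k_r$ near $\Sigma$, with $r\leq0$ in $M$. Multiplying $g$ by $(1+\alpha r^i)^2$, where $\alpha\in C^\infty(\Sigma)$ and $i\geq1$, changes $k_r$ to $(1+2\alpha r^i)k_r+O(r^{i+1})$. By Borel's lemma we can choose $\kappa$ so that $\det k_r=\det k_0+O(r^\infty)$. We then choose $w$ to remove the coefficient of $\partial_r$. The operator becomes $-\partial_r^2+Q$, where $Q$ is tangential with symbol $k^{ab}\eta_a\eta_b+q_1(\eta)+q_0$. Its Dirichlet-to-Neumann map is $\Lambda_P-\partial_\nu w$.

In the region $|\eta|^2:=k^{ab}\eta_a\eta_b>0$, solve $B^2+\partial_rB=Q$ for a classical pseudodifferential operator with principal symbol $|\eta|$. The decaying solutions of $\partial_ru=Bu$ solve the wave equation up to smooth errors, and the mixed problem corrects these by smooth functions. Hence $\Lambda_P-\partial_\nu w=B|_{r=0}$ microlocally in this region. The principal symbol determines $k_0$.

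Let $[\,\cdot\,]$ denote the difference between the two models. Suppose that $[k]=O(r^i)$, $[q_1]=O(r^{i-1})$ and, if $i\geq2$, $[q_0]=O(r^{i-2})$. Give $\eta$ weight $1$ and $r$ weight $-1$. The terms of top weight satisfy $(2|\eta|+\partial_r)[B]=[Q]$. Thus the symbol of $[B]|_{r=0}$ begins with
\[
(-1)^i(2|\eta|)^{-i-1}\Bigl(\partial_r^i[k^{ab}]\eta_a\eta_b-2|\eta|\,\partial_r^{i-1}[q_1]+4|\eta|^2\partial_r^{i-2}[q_0]\Bigr),
\]
where the last term is absent for $i=1$. This expression equals $-[\partial_\nu w]$ for $i=1$ and zero for $i\geq2$. Its odd part gives $\partial_r^{i-1}[q_1]=0$. Its even part shows that $\partial_r^i[k^{ab}]$ is a multiple of $k^{ab}$. That tensor is trace free by the normalization of the determinant, so it vanishes. The remaining scalar term vanishes too, and induction on $i$ proves the lemma.
\end{proof}

From now on $P_j$ and $g_j$ denote the normalized operators and metrics. It suffices to prove \eqref{eq:gauge} for them.

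\subsection{A common extension}\label{subsec:extension}

Assume that the maps agree on $I$ and that $g_1$ satisfies (S1). Fix an open interval $I_0\Subset I$. Continue the common boundary jets to $0\leq r\leq r_1$ for $t\in\overline{I_0}$. For small $r_1$, both $\mathrm dt$ and $\partial_t$ are timelike, and $\partial_rk_r(v,v)>0$ for every nonzero $k_r$-null vector $v$. Compose the coefficients with an increasing diffeomorphism $[0,\infty)\to[0,r_1)$ equal to the identity near zero. This gives an infinite collar with the same properties.

Along a geodesic in the collar, $\ddot r=\frac12\partial_rk_r(v,v)$, where $v$ is the tangential velocity. So every critical point of $r$ along a null geodesic is a strict minimum, and a null geodesic that moves outward never turns back. Cut the collar so far out that no causal curve joins the cut to $\{r\leq1\}$ during $I_0$. Close it with a compact cap, the same for both models.

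The function $t$ extends independently of $r$. Since $\partial_\nu t=0$ by \eqref{eq:metric}, an arbitrarily $C^1$-small change inside $M_j$ makes the extension smooth. We keep the name $t$. We obtain globally hyperbolic manifolds
\[
\hM_j=(M_j\cap\{t\in I_0\})\sqcup\hO
\]
whose time slices are compact Cauchy surfaces. The two operators coincide on the open set $\hO$. Sets such as $\{r\leq r_0\}$ are understood to include $M_j$.

Let $G_j^+$ and $G_j^-$ be the retarded and advanced Green operators, and put $E_j=G_j^+-G_j^-$. Write $J_j^\pm(y)$ for the causal future and past, and $J_j(y)$ for their union. Pairings and transposes are bilinear and use the metric volume. The boundary of $J_j^\pm(y)$ lies on null geodesics from $y$. Hence, for $x$ in the collar,
\begin{equation}\label{eq:tline}
\begin{gathered}
x\in J_j^+(y)\text{ if and only if the $t$-line through $x$ meets}\\
\text{a future null geodesic from $y$ at or before $x$,}
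\end{gathered}
\end{equation}
and similarly for the past.

\begin{lemma}\label{lem:green}
The kernels of $G_1^+$ and $G_2^+$ agree on $\hO\times\hO$. Two null vectors over $\hO$ lie on one geodesic of $\hM_1$ exactly when they lie on one geodesic of $\hM_2$. The causal relations between points of the collar also agree.
\end{lemma}

\begin{proof}
Let $f\in C_c^\infty(\hO)$. Inside the cylinder, replace $G_1^+f$ by the forward $P_2$-solution with the same Dirichlet trace. The normal derivatives match, so the resulting function is $G_2^+f$. Off the diagonal, the wave front relation of $G_j^+$ is the forward null bicharacteristic relation \cite[Theorem~6.5.3]{DH}. This proves the second assertion, and \eqref{eq:tline} gives the third.
\end{proof}

Until the end of Section~\ref{sec:continuation} we make the following assumption.
\begin{enumerate}
\item[(H)] Both cylinders are simple, and $T_0<T_1<\dots<T_5$ lie in $I_0$. For $i=0,1,3,4$, no null geodesic of $M_1$ or $M_2$ joins $\{t=T_i\}$ to $\{t=T_{i+1}\}$.
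\end{enumerate}
The last condition is stable under the small change of $t$ made above. Put
\[
\cO=\hO\cap\{T_1<t<T_4\}.
\]

\subsection{Light cones and twin points}

Fix a small $r_0>0$. For $\omega\in\Gamma$, let $\mu_\omega(s)$ be the point of $\{r=r_0\}$ over $\omega$ at time $s$. Define
\[
\psi_j(x,\omega)=\sup\{s:\mu_\omega(s)\in J_j^-(x)\}.
\]
This function is nondecreasing along future causal curves, and $\psi_1=\psi_2$ in the collar by Lemma~\ref{lem:green}.

Let $\cV_j$ be the open set of points in $\{r<r_0\}$ all of whose null geodesics reach $\{r=r_0\}$, in both directions, at times in $(T_1,T_4)$. By (H), it contains $M_j\cap\{T_2\leq t\leq T_3\}$ when $r_0$ is small.

\begin{lemma}\label{lem:cones}
If $r_0$ is small, the following hold for each $j$.
\begin{enumerate}
\item[(a)] A null geodesic segment in $\{r\leq r_0,\ T_0\leq t\leq T_5\}$ has no conjugate points and is the only causal curve between its endpoints.
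\item[(b)] If $y\in\cV_j$, every inextendible null geodesic that misses $y$ meets $\cO\setminus J_j(y)$.
\item[(c)] If $y\in\cV_j$, each line $\mu_\omega$ sends exactly one future null geodesic $\gamma_\omega$ through $y$. The function $\psi_j$ is smooth near $(x,\omega)$ for $x\in\gamma_\omega\cap\{r<r_0\}$. Its $x$-gradient is nonzero and tangent to the null geodesics from $\mu_\omega$. The map $\omega\mapsto\R_+\mathrm d_y\psi_j(y,\omega)$ is a diffeomorphism from $\Gamma$ onto the sphere of rays in one half of the null cone in $T_y^*\hM_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In a globally hyperbolic manifold, a null cut point is either conjugate or is reached by a second null geodesic \cite[Theorem~9.15]{BEE}. Suppose that pairs of either kind occur for arbitrarily small $r_0$. They accumulate at a pair of points of $M_j$. These points are distinct, because nearby points lie in a convex neighborhood that contains all causal curves between them. The limiting geodesics lie in $M_j$. Either there are two of them or the limiting pair is conjugate. Both cases contradict (S3).

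(b) For $t$ close to $T_4$, the connected time slices of $\{r\leq r_0\}$ meet $J_j^+(y)$ and miss its boundary. So they lie in $J_j^+(y)$. Likewise, the slices near $T_1$ lie in $J_j^-(y)$. A null geodesic missing $y$ crosses $\{t=t(y)\}$ outside $J_j(y)$. If it avoids $\cO\setminus J_j(y)$, it therefore contains a segment in $M_j$ from $J_j^-(y)$ to $J_j^+(y)$. The endpoints are also joined by a causal curve through $y$, contrary to (a).

(c) By the same observation, $\mu_\omega$ starts in $J_j^-(y)$. It leaves that set at a point joined to $y$ by a null geodesic, which is unique by (a). Consider the map $(s,v)\mapsto\exp_{\mu_\omega(s)}v$ on future null vectors. It is a local diffeomorphism along $\gamma_\omega$: there are no conjugate points, and its $s$-derivative is transversal to the light cone because $\mu_\omega$ is timelike. By (a), the $s$-component of the local inverse is $\psi_j$. Its level sets are light cones, which gives the assertion about the gradient. The last map in (c) has a smooth inverse, obtained by following a past null geodesic from $y$ to its transversal exit through $\{r=r_0\}$.
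\end{proof}

We call $y\in\cV_1$ and $p\in\cV_2$ \emph{twins} if $\psi_1(y,\cdot)=\psi_2(p,\cdot)$.

\begin{lemma}\label{lem:twins}
A point has at most one twin, and each point of $\cO\cap\cV_1=\cO\cap\cV_2$ is its own twin. The null geodesics through twins $y$ and $p$ agree in $\cO$, and
\begin{equation}\label{eq:samecone}
J_1(y)\cap\cO=J_2(p)\cap\cO .
\end{equation}
If $y_k\to y\in\cV_1$ and each $y_k$ has a twin $p_k$, then $p_k$ converges to a twin of $y$.
\end{lemma}

\begin{proof}
The null geodesics through $y$ are the future inward null normals of the graph of $\psi_1(y,\cdot)$ in $\{r=r_0\}$. So this graph determines them. Uniqueness now follows from Lemma~\ref{lem:cones}(a). The statements about $\cO$ follow from Lemma~\ref{lem:green} and \eqref{eq:tline}.

For the last assertion, either $p_k=y_k$ or $p_k\in M_2$. The null geodesics through $p_k$ have the same endpoints on $\{r=r_0\}$ as those through $y_k$. These endpoints stay in a compact part of $\{T_1<t<T_4\}$. Hence $(p_k)$ is precompact in $\cV_2$, and each limit point is a twin of $y$.
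\end{proof}

\subsection{Transplantation of solutions}

Let $\cS_j^k$ be the space of solutions of $P_ju=0$ on $\hM_j$ with Cauchy data in $H^k\times H^{k-1}$, and let $\cS_j=\bigcup_{k\in\R}\cS_j^k$. We use H\"ormander's theorem that Sobolev regularity of solutions propagates along null bicharacteristics \cite[Section~26.1]{Hor}.

\begin{proposition}\label{prop:transfer}
There are a finite-dimensional space $F\subset C^\infty(\hM_1)$ and a linear map $U$, bounded from $\cS_2^k$ to $\cH^k:=\cS_1^k+F$ for every $k$, such that
\begin{equation}\label{eq:transfer}
Uu=u\ \text{ in }\cO,\qquad (UE_2-E_1)f\in F\ \text{ for }f\in\cE'(\cO).
\end{equation}
\end{proposition}

\begin{proof}
By (H) and compactness, some $\zeta\in C_c^\infty(\hO\cap\{t<T_1\})$ is nonzero at a point of every null geodesic. Propagation of singularities and the closed graph theorem give
\[
\|v\|_k\leq C\bigl(\|\zeta v\|_{H^k}+\|v\|_{k-1}\bigr)\qquad\text{when }P_2^tv=0 .
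\]
This is the compactness argument of \cite{BLR}. It shows that $v\mapsto\zeta v$ has closed range and a finite-dimensional smooth kernel. By duality, $E_2(\zeta H^{k-1})$ is the annihilator of that kernel in $\cS_2^k$. It therefore has a finite-dimensional smooth complement that is independent of $k$. In the same way, the $P_1$-solutions that vanish in $\hO\cap\{t>T_4\}$ are smooth and form a finite-dimensional space.

If $u=E_2(\zeta f)$, then $E_1(\zeta f)=u$ in $\hO\cap\{t>T_1\}$, by Lemma~\ref{lem:green}. A $P_1$-solution with this property is unique modulo a finite-dimensional space of smooth solutions. We fix it by requiring finitely many test functions to annihilate it, and call it $Uu$. Boundedness follows from the open mapping theorem. On the complement, let $Uu$ be any smooth extension of $u|_{\hO}$ to $\hM_1$, chosen linearly. Let $F$ be the span of these extensions.

For $f\in\cE'(\cO)$, the function $(UE_2-E_1)f$ lies in $\cS_1+F$ and vanishes in $\hO\cap\{t>T_4\}$. All such functions are smooth and form a finite-dimensional space. We add that space to $F$.
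\end{proof}

Put $\cH=\bigcup_k\cH^k$, write $\|\cdot\|_k$ for a Hilbert norm on $\cH^k$, and set
\[
E_y=E_1\delta_y,\qquad K_p=UE_2\delta_p .
\]
Then $E_y$ is supported in $J_1(y)$, and $K_p$ vanishes in $\cO\setminus J_2(p)$. As functions of $y$ and $p$, these families are smooth and are annihilated by $P_1^t$ and $P_2^t$, respectively.

Since $P_1u$ is smooth for $u\in\cH$, propagation of singularities and the closed graph theorem give the following fact.
\begin{enumerate}
\item[(P)] Let $Y$ and $\cO'$ be open, and suppose that every null geodesic meeting $Y$ meets $\cO'$. Then restriction maps $\{u\in\cH^{-k}:u|_{\cO'}=0\}$ continuously into $C^\infty(Y)$.
\end{enumerate}

\section{A Marchenko identity at a point}\label{sec:marchenko}

This section studies the spaces
\[
\cN_y=\{u\in\cH:\ u=0\text{ in }\cO\setminus J_1(y)\}.
\]
Unique continuation would force their elements to vanish outside $J_1(y)$. We show that their elements of bounded order form finite-dimensional spaces, and we describe their singularities at $y$.

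Fix twins $y_0\in M_1$ and $p_0\in M_2$. Subtract $\psi_1(y_0,\omega)$ from both functions $\psi_j$, so that $\psi_1(y_0,\cdot)=\psi_2(p_0,\cdot)=0$. After shifting $t$, choose coordinates $y=(t,y')$ centered at $y_0$ in which the volume density is one. Write
\[
\xi(y,\omega)=\mathrm d_y\psi_1(y,\omega)=(\xi_0,\xi_1,\dots,\xi_n)=(\xi_0,\xi').
\]
The letter $H$ denotes the Heaviside function.

\subsection{Progressing waves}

For each $\omega$, take a thin tube of $g_j$-null geodesics from $\mu_\omega$ around $\gamma_\omega$, restricted to $\{r\leq 3r_0/4\}$. We may assume that $|\psi_j|<1/2$ there. Let $\chi=1$ for $r\leq r_0/4$ and $\chi=0$ for $r\geq r_0/2$. The tube meets $\supp\mathrm d\chi$ in an incoming part and an outgoing part. Both parts lie in $\cO$ and are the same for $j=1,2$. The first is earlier than $y_0$ and $p_0$, and the second is later than both.

Since $\mathrm d\psi_j$ is null, for any amplitude $b$ and profile $\varphi$ we have
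\[
P_j^t\bigl(b\,\varphi(\psi_j-s)\bigr)=(P_j^tb)\,\varphi(\psi_j-s)+(\mathcal L_jb)\,\varphi'(\psi_j-s),
\]
where $\mathcal L_j$ is a transport operator along the rays. Solve $\mathcal L_jb_{j,0}=0$ and $\mathcal L_jb_{j,k+1}=-P_j^tb_{j,k}$. On the incoming end of the tube, prescribe a cutoff equal to one near $\gamma_\omega$ for $k=0$, and zero for $k>0$. A Borel sum $\tilde b_j$ of $\sum_kb_{j,k}(\psi_j-s)^k/k!$ gives waves
\[
\phi_j(x,s,\omega)=\tilde b_j(x,s,\omega)\,H(\psi_j(x,\omega)-s).
\]
The function $P_j^t\phi_j$ is smooth in all variables, and $\chi\phi_j$ has compact support in the tube. With the same choices for both models, $\phi_1=\phi_2$ on the incoming part. The amplitudes $b:=b_{1,0}$ and $b_{2,0}$ do not vanish near $y_0$ and $p_0$.

For $u\in\mathcal D'(\cO)$, define a distribution on $Z=(-1,1)\times\Gamma$ by
\[
Ru(s,\omega)=\bigl\langle[P_1,\chi]u,\phi_1(\cdot,s,\omega)\bigr\rangle_{\mathrm{in}},
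\]
where the pairing is over the incoming part. Integrating $\phi_1$ against a test function of $s$ gives a smooth function of $(x,\omega)$. Hence
\begin{equation}\label{eq:moment}
u\mapsto\int Ru(s,\cdot)\,\varphi(s,\cdot)\,\mathrm ds\quad\text{is smoothing for each }\varphi\in C_c^\infty(Z).
\end{equation}

\begin{lemma}\label{lem:marchenko}
There is a linear map $S$, continuous from every $\cH^{-k}$ to $C^\infty(\overline Z)$, with the following property. Let $j=1$ and $y$ be near $y_0$, or let $j=2$ and $y$ be near $p_0$. If $u\in\cH$ vanishes in $\cO\setminus J_j(y)$, then
\begin{equation}\label{eq:marchenko}
Ru-H(\psi_j(y,\omega)-s)\,Su\quad\text{is supported in }\{s=\psi_j(y,\omega)\}.
\end{equation}
For distributions $f$ supported near $y_0$ or $p_0$, respectively,
\begin{equation}\label{eq:REf}
RE_jf=\langle f,\phi_j\rangle+\text{a smoothing operator applied to }f .
\end{equation}
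In particular,
\begin{equation}\label{eq:REy}
RE_y=H(\psi_1(y,\omega)-s)\,SE_y,\qquad RK_p=H(\psi_2(p,\omega)-s)\,SK_p,
\end{equation}
and the jumps are $b(y,\omega)$ and $b_{2,0}(p,\omega)$.
\end{lemma}

\begin{proof}
Green's formula gives
\[
Ru+\langle[P_1,\chi]u,\phi_1\rangle_{\mathrm{out}}=\langle u,\chi P_1^t\phi_1\rangle-\langle P_1u,\chi\phi_1\rangle .
\]
The right side is smooth in $(s,\omega)$, because $P_1u\in P_1F$ is smooth and $\mathrm d_x\psi_1\neq0$. Define $Su$ as the right side minus $\langle[P_1,\chi]u,\tilde b_1\rangle_{\mathrm{out}}$. Then
\[
Ru=Su+\bigl\langle[P_1,\chi]u,\tilde b_1H(s-\psi_1)\bigr\rangle_{\mathrm{out}} .
\]
On the incoming part, $u$ is supported in $J_j^-(y)$, where $\psi_1=\psi_j\leq\psi_j(y,\omega)$. So $Ru=0$ for $s>\psi_j(y,\omega)$. On the outgoing part, $u$ is supported in $J_j^+(y)$, where $\psi_1\geq\psi_j(y,\omega)$. So $Ru=Su$ for $s<\psi_j(y,\omega)$. This proves \eqref{eq:marchenko}.

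The function $-G_j^-f$ equals $E_jf$ on the incoming part and vanishes on the outgoing part. Green's formula for it on $\hM_j$ reads $RE_jf=\langle f,\phi_j\rangle-\langle G_j^-f,\chi P_j^t\phi_j\rangle$, which is \eqref{eq:REf}. It follows that $RE_y$ and $RK_p=RE_2\delta_p$ are bounded functions with the stated jumps. Now \eqref{eq:marchenko} gives \eqref{eq:REy}.
\end{proof}

For $y$ near $y_0$, we use the variable $\tau=\psi_1(y,\omega)-s$ in place of $s$. A distribution on $Z$ has \emph{order $\mu\geq0$ at $y$} if it has the form
\[
\sum_{j=1}^\mu\alpha_j(\omega)\,\delta^{(j-1)}(\tau)+H(\tau)\varphi(\tau,\omega)
\]
with smooth $\alpha_j$ and $\varphi$. We allow $\alpha_\mu=0$. Its \emph{symbol} is the formal series
\[
\sum_{j\leq\mu}\alpha_j(\omega)\lambda^j,\qquad \alpha_{-k}=\partial_\tau^k\varphi|_{\tau=0}\ \text{ for }k\geq0 .
\]
Thus $\partial_\tau$ acts on symbols as multiplication by $\lambda$. For a family depending on $y$, differentiation in $y$ at fixed $s$ acts as $\partial_y+\lambda\xi$.

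If $u\in\cN_y$, then \eqref{eq:marchenko} shows that $Ru$ has this form with $\varphi=Su$. The coefficients $\alpha_j$ are smooth by \eqref{eq:moment}. We denote the symbol by $\sym u$, and let $\cN_y^\mu$ be the subspace on which $Ru$ has order $\mu$. By \eqref{eq:REy},
\begin{equation}\label{eq:symE}
\sym\partial_y^\beta E_y=b\,\xi^\beta\lambda^{|\beta|}+\text{lower powers of }\lambda .
\end{equation}
Let $\cP_j(y)\subset C^\infty(\Gamma)$ be the span of the functions $b\,\xi^\beta$ with $|\beta|=j$, and let $\cP_j(y)=0$ for $j<0$. Over each $\xi'\neq0$ there are exactly two null covectors. So the functions with $\beta_0\leq1$ form a basis of $\cP_j(y)$.

\subsection{Ellipticity and finite dimensionality}

Fix a cutoff $\chi_0(y')$ with small support, equal to one near zero. For $u\in\cH$, write
\begin{equation}\label{eq:source}
f=\chi_0\,[P_1,H(t)]u=\delta(t)f_0(y')+\delta'(t)f_1(y').
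\end{equation}
The pair $(f_0,f_1)$ is a differential expression in the Cauchy data of $u$ at $t=0$.

\begin{lemma}\label{lem:elliptic}
There is an open set $\cO_0\Subset\cO\setminus J_1(y_0)$ such that, for all $k,k'\in\R$,
\begin{equation}\label{eq:elliptic}
\|u\|_{k'-n}\leq C\bigl(\|Ru\|_{H^{k'}}+\|u\|_{-k}\bigr)\qquad\text{if }u\in\cH^{-k}\text{ and }u|_{\cO_0}=0 .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cones}(b) and compactness, we can choose $\cO_0$ to meet all null geodesics that cross $\{t=0\}$ near $\supp(1-\chi_0)$. By (P), the map $u\mapsto u-E_1f$ is then smoothing on functions vanishing in $\cO_0$. In view of \eqref{eq:REf}, it remains to invert the generalized Radon transform $\cR(f_0,f_1)=\langle f,\phi_1\rangle$ modulo smoothing operators. We argue as in \cite{Bey}.

The kernel acting on $f_i$ has phase $\sigma(\psi_1(0,y',\omega)-s)$. Its leading amplitude is a constant multiple of $\sigma^{-1}b\,(-\mathrm i\sigma\xi_0)^i$. Let $\chi_1\in C_c^\infty(-1,1)$ equal one on $[-\frac12,\frac12]$. The kernel of $\cR^*\chi_1\cR$ has phase
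\[
\sigma\bigl(\psi_1(0,y',\omega)-\psi_1(0,x',\omega)\bigr)=(y'-x')\cdot\sigma\eta(x',y',\omega),\qquad\eta(0,0,\omega)=\xi'(y_0,\omega).
\]
By Lemma~\ref{lem:cones}(c), for small $x',y'$ the map $(\sigma,\omega)\mapsto\sigma\eta$ is a diffeomorphism from each half $\pm\sigma>0$ onto $\R^n\setminus0$. Hence $\cR^*\chi_1\cR$ is a $2\times2$ matrix of pseudodifferential operators. Its principal symbol at $\xi'$ is a positive combination of the two matrices $\overline{v_\pm}\otimes v_\pm$. Here $v_\pm=(1,-\mathrm i\xi_0^\pm)$, and $(\xi_0^\pm,\xi')$ are the two null covectors over $\xi'$. The vectors $v_\pm$ are independent. So the operator is elliptic of order $-n-1$ when $f_1$ is weighted by one derivative. Its parametrix gives a left parametrix for $\cR$, and \eqref{eq:elliptic} follows.
\end{proof}

\begin{lemma}\label{lem:compact}
Given integers $\mu,k_1\geq0$, there is $k_0$ with the following property. Suppose that $y$ is near $y_0$, that $u\in\cH^{-k}$ vanishes in $\cO_0$, and that
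\[
Ru=\sum_{j=1}^\mu\alpha_j\,\delta^{(j-1)}(\tau)+H(\tau)Su+\cE .
\]
Then, with a constant independent of $y$,
\begin{equation}\label{eq:compact}
\|u\|_{-k_0}+\sum_{j=1}^\mu\|\alpha_j\|_{H^{-k_1}}\leq C_k\bigl(\|u\|_{-k}+\|\cE\|_{H^{-k_1}}\bigr).
\end{equation}
In particular, $\dim\cN_y^\mu$ is bounded uniformly for $y$ near $y_0$.
\end{lemma}

\begin{proof}
Integrate the identity in $s$ against $\tau^{j-1}$ times a cutoff near $\tau=0$. By \eqref{eq:moment} and the continuity of $S$, this bounds $\alpha_j$ as stated. The identity then bounds $Ru$ in $H^{-k_1-\mu}$, and \eqref{eq:elliptic} gives \eqref{eq:compact} with $k_0=k_1+\mu+n$.

It follows that $\cN_y^\mu\subset\cH^{-k_0}$, and that $\|u\|_{-k_0}\leq C\|u\|_{-k_0-1}$ on this space, uniformly in $y$. Compactness of the Sobolev embedding bounds its dimension.
\end{proof}

\subsection{Leading singularities}

Write $\check f(\xi)=\langle f,e^{\mathrm i\xi\cdot y}\rangle$. For $j\geq1$ and $\alpha\in C^\infty(\Gamma)$, define a pair $\mathbf k_j[\alpha]=(\mathsf k_0,\mathsf k_1)$ of homogeneous distributions on $\R^n$ by
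\begin{equation}\label{eq:kdef}
\check{\mathsf k}_0(\sigma\xi')-\mathrm i\sigma\xi_0\,\check{\mathsf k}_1(\sigma\xi')=(\mathrm i\sigma)^j\,\frac{\alpha(\omega)}{b(y_0,\omega)},\qquad\xi=\xi(y_0,\omega),\quad\sigma\in\R\setminus0 .
\end{equation}
The two null covectors over each spatial frequency determine $\check{\mathsf k}_0$ and $\check{\mathsf k}_1$. These are smooth away from zero and homogeneous of degrees $j$ and $j-1$. So $\mathsf k_0$ and $\mathsf k_1$ are smooth away from zero and have degrees $-n-j$ and $1-n-j$. Moreover,
\begin{equation}\label{eq:kder}
\mathbf k_{j+1}[\xi_1\alpha]=-\partial_1\mathbf k_j[\alpha].
\end{equation}

\begin{lemma}\label{lem:leading}
\begin{enumerate}
\item[(a)] If $\mathbf k_j[\alpha]$ vanishes in an open half-space whose boundary contains the origin, then $\alpha\in\cP_j(y_0)$.
\item[(b)] Let $j\geq2$ and $u\in\cN_{y_0}^j$, and let $\alpha$ be the coefficient of $\lambda^j$ in $\sym u$. With the notation \eqref{eq:source}, as $\epsilon\downarrow0$,
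\[
\bigl(\epsilon^{n+j}f_0(\epsilon\,\cdot),\ \epsilon^{n+j-1}f_1(\epsilon\,\cdot)\bigr)\longrightarrow\mathbf k_j[\alpha]\qquad\text{in }C^\infty(\R^n\setminus0).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since \eqref{eq:kdef} holds for both signs of $\sigma$, each component of $\mathbf k_j[\alpha]$ is even or odd. It therefore vanishes in the opposite half-space too, and by continuity it is supported at the origin. Its Fourier transform is then a homogeneous polynomial.

(b) The distribution $Ru$ is conormal to $\{\tau=0\}$. After localization, the Fourier transform of $\partial_\tau Ru$ in $\tau$ has the asymptotic expansion $\sym u$ with $\lambda=\mathrm i\sigma$. Let $f^\circ=\chi_0\mathbf k_j[\alpha]$. By stationary phase, $\partial_\tau\cR f^\circ$ is conormal, and its leading amplitude is $b(y_0,\omega)$ times the left side of \eqref{eq:kdef}. Hence $\partial_\tau\cR(f-f^\circ)$ has an amplitude of order $j-1$.

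Apply the left parametrix from Lemma~\ref{lem:elliptic}. Since $\psi_1(y_0,\cdot)=0$, the change of variables in that proof shows that $f-f^\circ$ is conormal to the origin. The Fourier transforms of its components are symbols of orders $j-1$ and $j-2$. These components are therefore $O(|y'|^{1-n-j})$ and $O(|y'|^{2-n-j})$, and each derivative costs one more power of $|y'|$. This proves the limit.
\end{proof}

We also need to divide by $\xi_1$. It matters here that $\partial_1$ is spacelike and that $n\geq2$.

\begin{lemma}\label{lem:division}
For $j\in\mathbb Z$, $i\geq0$ and $\alpha\in C^\infty(\Gamma)$, uniformly for $y$ near $y_0$,
\[
\dist_{C^0}\bigl(\alpha,\cP_j(y)\bigr)\leq C_{ij}\dist_{C^i}\bigl(\xi_1^i\alpha,\cP_{j+i}(y)\bigr).
\]
\end{lemma}

\begin{proof}
Use an orthonormal frame whose first spatial vector is parallel to $\partial_1$ to identify $\Gamma$ with the unit sphere $\{|\theta|=1\}$ in $\R^n$. Up to nonvanishing factors that are smooth in $y$, the function $\xi_1$ becomes $\theta_1$. The space $\cP_j(y)$ becomes the space $\Pi_j$ of polynomials of degree at most $j$ on the sphere.

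An element of $\Pi_{j+1}$ that vanishes on the equator $\theta_1=0$ belongs to $\theta_1\Pi_j$. Indeed, its part independent of $\theta_1$ is divisible by $1-\theta_2^2-\dots-\theta_n^2=\theta_1^2$. So restriction to the equator is injective on a fixed complement of $\theta_1\Pi_j$ in $\Pi_{j+1}$.

Suppose that $\theta_1\alpha=\theta_1p'+p''+\rho$, with $p'\in\Pi_j$ and $p''$ in that complement. Restricting to the equator gives $\|p''\|\leq C\|\rho\|_{C^0}$. Since $\theta_1$ has simple zeros,
\[
\|\alpha-p'\|_{C^k}\leq C\|\theta_1(\alpha-p')\|_{C^{k+1}}\leq C\|\rho\|_{C^{k+1}} .
\]
Apply this estimate $i$ times.
\end{proof}

\section{Finite rank over the matched region}\label{sec:rank}

We now define the region in which the two models have been identified. The definition allows a smooth error, since we have no unique continuation to remove it. The point of this section is that the error has uniformly bounded rank.

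\begin{definition}
A point of $\cV_1$ is \emph{matched} if it has a neighborhood $Y$ with the following properties. Every $y\in Y$ has a twin $\Phi(y)$, and $\Phi$ is a diffeomorphism onto an open set. For some smooth nonvanishing $a$, the kernel $a(y)K_{\Phi(y)}-E_y$ is smooth on $\hM_1\times Y$. We denote the open set of matched points by $W$.
\end{definition}

The map $\Phi$ and the function $a$ are unique, so they are defined on all of $W$. By \eqref{eq:transfer}, $W$ contains $\cO\cap\cV_1$, and there $\Phi=\operatorname{Id}$ and $a=1$.

\begin{lemma}\label{lem:matched}
On $W$ we have $\Phi^*g_2=\kappa^2g_1$ and $\Phi^*P_2=\kappa^{-2}w^{-1}P_1w$, with $\kappa=w=1$ in $\cO\cap\cV_1$. For $x_*\in W$, the kernel $K_p(x)-w(x)E_2(\Phi(x),p)$ is smooth near $(x_*,\Phi(x_*))$.
\end{lemma}

\begin{proof}
Apply $\widetilde P=(\Phi^*P_2^t)\,a^{-1}$ in the variable $y$. It annihilates $aK_{\Phi(y)}$, so $\widetilde PE_y$ is smooth. Write $\widetilde P=\varrho P_1^t+P'$, where $P'$ has no $\partial_t^2$ term. Then $P'E_y$ is a smooth solution. Its Cauchy data on the slice through $y$ are supported at $y$, so they vanish. They also determine the coefficients of $P'$ at $y$. Hence $P'=0$.

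Comparing principal symbols gives $\Phi^*g_2=\kappa^2g_1$ with $a\varrho=\kappa^{-2}$; the factor is positive because the dimension is at least three. Transposition gives
\[
\Phi^*P_2=a\,\kappa^{-n-1}P_1w=\kappa^{-2}w^{-1}P_1w,\qquad w=\varrho\,\kappa^{n+1}.
\]
The map $\Phi$ preserves time orientation, because $\psi_2(\Phi(y),\cdot)=\psi_1(y,\cdot)$. Local uniqueness of retarded and advanced fundamental solutions now gives
\[
E_1(x,y)=w(x)\,a(y)\,E_2(\Phi(x),\Phi(y))
\]
near $(x_*,x_*)$. This proves the last assertion.
\end{proof}

Let $y_0$, $p_0$ and the coordinates be as in Section~\ref{sec:marchenko}. A point $x\neq y_0$ of $\{t=0\}$ lies outside $J_1(y_0)$. By Lemma~\ref{lem:cones}(b), some open set $\cO_x\Subset\cO\setminus J_1(y_0)$ meets all null geodesics passing near $x$. By (P), every distribution $Q$ supported at $x$ defines a continuous functional on
\begin{equation}\label{eq:Ox}
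\{u\in\cH^{-k}:u|_{\cO_x}=0\}.
\end{equation}
By \eqref{eq:samecone}, $K_p$ vanishes in $\cO_x$ for $p$ close to $p_0$.

\begin{proposition}\label{prop:rank}
There is an integer $m_0$ with the following property. Let $x\in W\cap\{t=0\}$ be close to $y_0$ and different from it. Then the space of distributions supported at $x$ has a subspace $\cQ_x$ of codimension at most $m_0$ such that
\[
\langle Q,K_p\rangle=0
\]
for all $Q\in\cQ_x$ and all $p$ in a neighborhood of $p_0$ depending on $x$.
\end{proposition}

\begin{proof}
For $Q$ supported at $x$, define distributions on $\hM_2$ by
\[
\langle v_Q,f\rangle=\langle Q,UE_2f\rangle,\qquad\langle v_Q^0,f\rangle=\langle Q,w\,\Phi^*E_2f\rangle .
\]
Both solve $P_2^tv=0$, and $v_Q^0$ is supported in $J_2(\Phi(x))$. By Lemma~\ref{lem:matched}, their difference is smooth near $\Phi(x)$.

Suppose that $Q$ annihilates $F$. Then \eqref{eq:transfer} shows that $v_Q$ vanishes in $\cO\setminus J_1(x)=\cO\setminus J_2(\Phi(x))$. By Lemma~\ref{lem:cones}(b), every null geodesic meets this set or passes through $\Phi(x)$. So $v_Q-v_Q^0$ is a smooth solution that vanishes in $\cO\setminus J_2(\Phi(x))$.

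The dimension bound in Lemma~\ref{lem:compact} involves only one operator. We apply it to $P_2^t$ at $p_0$, with $F=0$. Since $\Phi(x)$ is close to $p_0$ by Lemma~\ref{lem:twins}, these smooth solutions form a space of dimension bounded independently of $x$. Hence
\[
\cQ_x=\{Q:\ Q\text{ annihilates }F,\ v_Q=v_Q^0\}
\]
has bounded codimension.

Finally, $\psi_2(\Phi(x),\omega)=\psi_1(x,\omega)=\xi'(y_0,\omega)\cdot x'+O(|x'|^2)$ takes both signs, while $\psi_2(p_0,\cdot)=0$. By monotonicity of $\psi_2$, we have $p_0\notin J_2(\Phi(x))$. Thus $\langle Q,K_p\rangle=v_Q(p)=0$ near $p_0$ for $Q\in\cQ_x$.
\end{proof}

\section{Continuation of the matched region}\label{sec:continuation}

The following proposition takes the place of unique continuation.

\begin{proposition}\label{prop:local}
Let $y_0\in M_1\cap\cV_1$. Suppose that, within the time slice through $y_0$, the point $y_0$ lies on the boundary of an open coordinate ball $\mathbb B\subset W$. Then $y_0\in W$.
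\end{proposition}

By Lemma~\ref{lem:twins}, $y_0$ has a twin $p_0$, so Sections~\ref{sec:marchenko} and~\ref{sec:rank} apply. We shrink $\mathbb B$ so that Proposition~\ref{prop:rank} holds at all its points. Using Lemma~\ref{lem:compact}, we fix an integer $m$ such that
\begin{equation}\label{eq:m}
\dim\cN_y^0\leq m\qquad\text{for }y\text{ near }y_0 .
\end{equation}

\subsection{The defect of a transplanted point source}

Choose $\omega_0,\dots,\omega_n\in\Gamma$ so that the functions $\psi_j(\cdot,\omega_i)$ are coordinates near $y_0$ for $j=1$ and near $p_0$ for $j=2$. By Lemma~\ref{lem:cones}(c), a generic choice works. Define a diffeomorphism $\Phi$ near $y_0$ by $\psi_2(\Phi(y),\omega_i)=\psi_1(y,\omega_i)$ for $0\leq i\leq n$. Put
\[
\vartheta(y,\omega)=\psi_2(\Phi(y),\omega)-\psi_1(y,\omega),\qquad D_y=a(y)K_{\Phi(y)}-E_y .
\]
We choose $a(y)$ so that $SD_y$ vanishes at $\tau=0$, $\omega=\omega_0$. By \eqref{eq:REy}, the function $a$ is smooth and nonzero near $y_0$. Also, $\varphi_y:=a(y)SK_{\Phi(y)}$ does not vanish at $\tau=0$.

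By \eqref{eq:REy} and Taylor's formula for $H(\tau+\vartheta)$,
\begin{equation}\label{eq:defect}
\begin{gathered}
RD_y=d_1(y)\,\delta(\tau)+H(\tau)SD_y+\cE_y,\qquad d_1=\vartheta\,\varphi_y|_{\tau=0},\\
\cE_y=\vartheta^2\varphi_y\int_0^1(1-\varsigma)\,\delta'(\tau+\varsigma\vartheta)\,\mathrm d\varsigma .
\end{gathered}
\end{equation}
Let $d(y)=\sum_{j\leq1}d_j(y)\lambda^j$ be the symbol of $RD_y-\cE_y$. Its coefficients are smooth in $(y,\omega)$.

By construction, $d_1$ vanishes at $\omega_0,\dots,\omega_n$ and $d_0$ vanishes at $\omega_0$. These evaluations are injective on $\cP_1(y)$ and $\cP_0(y)$. Therefore
\begin{equation}\label{eq:transversal}
\|d_j(y)\|_{C^0}\leq C\dist_{C^0}\bigl(d_j(y),\cP_j(y)\bigr),\qquad j\leq1 .
\end{equation}
At matched points near $y_0$, Lemma~\ref{lem:twins} shows that our $\Phi$ is the twin map. Comparing jumps in \eqref{eq:REy} shows that our $a$ is the function in the definition of $W$. So $d=0$ at these points. Since they form an open set accumulating at $y_0$,
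\begin{equation}\label{eq:flat}
\text{every }d_j\text{ vanishes to infinite order at }y=y_0 .
\end{equation}

We must show that $d$ vanishes near $y_0$. Let $e$ be the coordinate vector in the direction $y^1$, and put
\[
\cN^*=\{u\in\cN_{y_0}:\ \langle Q,u\rangle=0\text{ for all }x\in\mathbb B\text{ and }Q\in\cQ_x\}.
\]
For $L\geq1$, let $\cF_L$ be the space of polynomials $u(z)=\sum_{l<L}u_lz^l$ with coefficients in $\cN^*$ such that
\begin{equation}\label{eq:FL}
e^{-\lambda\psi_1(ze,\omega)}\sum_{l<L}z^l\sym u_l\equiv\sum_{l<L}\ \sum_{j\leq m+1}\alpha_{jl}(\omega)\lambda^jz^l\pmod{z^L}.
\end{equation}
The condition is that no power above $\lambda^{m+1}$ occurs. It says that $Ru(z)$ has order $m+1$ at the moving point $ze$, modulo $z^L$. It implies $u_l\in\cN_{y_0}^{m+1+l}$, so $\cF_L$ is finite dimensional.

Let $q$ be the number of multi-indices $\beta$ with $|\beta|\leq m+1$ and $\beta_0\leq1$. For these $\beta$, the Taylor polynomials of
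\begin{equation}\label{eq:trivial}
z^l\,\partial_y^\beta E_y\big|_{y=ze}
\end{equation}
belong to $\cF_L$, since their coefficients vanish outside $J_1(y_0)$. We now estimate $\dim\cF_L$ from both sides.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
There is a constant $C$ such that $\dim\cF_L\leq(q+m)L+C$ for all $L$.
\end{lemma}

\begin{proof}
Put $L_0=2(m+1)+m_0$, and let $u\in\cF_L$ with $L\geq L_0$. In the notation \eqref{eq:FL}, let $\mu=\sup\{j-l:\alpha_{jl}\neq0\}$. Suppose that $\mu\geq1$. Write $\pi_i=\alpha_{\mu+i,i}$, with $\pi_i=0$ if $\mu+i>m+1$. In particular, $\pi_i=0$ for $i>m$.

\step{Step 1: blow-up at $y_0$.}
Since $\psi_1(ze,\omega)=z\xi_1+O(z^2)$, the coefficient $u_l$ has order $\mu+l$. For $m<l<L_0$, the coefficient of $\lambda^{\mu+l}$ in its symbol is $\sum_{i\leq m}\xi_1^{l-i}\pi_i/(l-i)!$. By Lemma~\ref{lem:leading}(b) and \eqref{eq:kder}, the rescaled data \eqref{eq:source} of $u_l$ converge to
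\[
\mathbf k^{(l)}=\sum_{i=0}^m\frac{(-\partial_1)^{l-i}}{(l-i)!}\,\mathbf k_{\mu+i}[\pi_i].
\]

Fix $x'$ in the open half-space tangent to $\mathbb B$ at $y_0$. Then $x=(0,\epsilon x')\in\mathbb B$ for small $\epsilon>0$. The Taylor series at $x$ of all elements of $\cN^*$ annihilate $\cQ_x$, so they span at most $m_0$ dimensions. Rank cannot increase in a limit. Hence the Taylor series of the $\mathbf k^{(l)}$ at $x'$ span at most $m_0$ dimensions.

The $\mathbf k^{(l)}$ have different degrees of homogeneity. Their nonzero Taylor series are therefore eigenvectors of $(y'\cdot\partial,\ y'\cdot\partial-1)$ with different eigenvalues, and are independent. There are $m+1+m_0$ values of $l$. So $\mathbf k^{(l)}$ vanishes to infinite order at $x'$ for at least $m+1$ of them.

\step{Step 2: the leading coefficients are polynomial.}
For each of these values, apply $l!\,(-\partial_1)^{L_0-l}$ and evaluate at $x'$. This gives
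\[
\sum_{i=0}^ml(l-1)\cdots(l-i+1)\;\mathbf k_{\mu+L_0}\bigl[\xi_1^{L_0-i}\pi_i\bigr](x')=0 .
\]
The left side is a polynomial in $l$ of degree at most $m$ with $m+1$ zeros. Thus every $\mathbf k_{\mu+L_0}[\xi_1^{L_0-i}\pi_i]$ vanishes at $x'$, and hence in the whole half-space. Lemmas~\ref{lem:leading}(a) and~\ref{lem:division} give $\pi_i\in\cP_{\mu+i}(y_0)$.

\step{Step 3: counting.}
By \eqref{eq:symE}, we can subtract a combination of the families \eqref{eq:trivial} that cancels all $\pi_i$ and so lowers $\mu$. We repeat this until $\mu\leq0$. It follows that the original coefficient $u_0$ lies in
\[
\cN_{y_0}^0+\operatorname{span}\{\partial_y^\beta E_y|_{y=y_0}:\ |\beta|\leq m+1,\ \beta_0\leq1\}.
\]
This space has dimension at most $m+q$. If $u_0=0$, then $u(z)/z\in\cF_{L-1}$. Hence $\dim\cF_L\leq\dim\cF_{L-1}+q+m$ for $L\geq L_0$.
\end{proof}

\subsection{The lower bound}

A nonzero defect and its first $m$ derivatives produce $(m+1)L$ further families. Two difficulties arise: the defect is flat at $y_0$, and \eqref{eq:defect} contains the error $\cE_y$. We handle both by choosing the scale carefully.

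\begin{lemma}\label{lem:lower}
Suppose that some $d_j$ with $j\geq-m$ does not vanish identically in any neighborhood of $y_0$. Then $\dim\cF_L\geq(q+m+1)L$ for all $L$.
\end{lemma}

\begin{proof}
Fix $L$ and an integer $A>2L+3m+2$. Let $y$ run through a sequence tending to $y_0$ at which the given $d_j$ is nonzero. We suppress the index of the sequence and take all limits along a fixed free ultrafilter.

\step{Step 1: choice of scale.}
Consider the continuous function
\[
\Theta(\varepsilon)=\max\bigl\{\varepsilon^{-A-2j}\|d_j(y+ze)\|_{C^0}:\ |z|\leq\varepsilon,\ -A\leq j\leq1\bigr\}.
\]
It tends to infinity as $\varepsilon\downarrow0$, because $A>2m$. By \eqref{eq:flat}, $\Theta(|y|)<1$ when $y$ is close to $y_0$. Choose $\varepsilon<|y|$ with $\Theta(\varepsilon)=1$, and replace $y$ by a point of the segment where the maximum is attained.

On an interval of length $2\varepsilon$, every smooth function satisfies
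\[
\varepsilon^l\sup|\rho^{(l)}|\leq C_k\bigl(\sup|\rho|+\varepsilon^k\sup|\rho^{(k)}|\bigr),\qquad l\leq k.
\]
Take $k$ large. The Taylor coefficients in $d_j(y+ze)\sim\sum_ld_{jl}z^l$ then satisfy
\begin{equation}\label{eq:scale}
\|d_{jl}\|_{C^0}\leq C_{jl}\,\varepsilon^{A+2j-l}\ \text{ for all }j,l,\qquad\|d_{j0}\|_{C^0}=\varepsilon^{A+2j}\ \text{ for some }j\in[-A,1].
\end{equation}
For $j<-A$ the first bound holds simply because $d_j$ is smooth. By \eqref{eq:defect}, we also have $\partial_1^l\vartheta(y,\cdot)=O(\varepsilon^{A-l})$ in $C^0$.

\step{Step 2: approximate families.}
Take coefficients $B=(B_{il})$ and $B'=(B'_{\beta l})$, where $0\leq l<L$, $0\leq i\leq m$, and $\beta$ is as in \eqref{eq:trivial}. There are $(q+m+1)L$ of them. Set
\[
u(z)=\Bigl(\sum B_{il}\,z^l\,\partial_1^iD+\sum B'_{\beta l}\,z^l\,\partial^\beta E\Bigr)_{y+ze},
\]
where the derivatives act on the parameter. Let $\mathbf u=(u_0,\dots,u_{L-1})$ be its first $L$ Taylor coefficients.

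By \eqref{eq:samecone}, the $u_l$ vanish near any given compact subset of $\cO\setminus J_1(y_0)$ once $y$ is close to $y_0$. By Proposition~\ref{prop:rank}, they are also annihilated by $\cQ_x$ for any given $x\in\mathbb B$ once $y$ is close to $y_0$.

Put $\tau=\psi_1(y+ze,\omega)-s$. Differentiating \eqref{eq:REy} and \eqref{eq:defect} gives
\begin{equation}\label{eq:approx}
Ru(z)=\sum_{j=1}^{m+1}\alpha_j(z)\,\delta^{(j-1)}(\tau)+H(\tau)Su(z)+\cE(z).
\end{equation}
Each term of each Taylor coefficient of $\cE$ contains two factors that are derivatives of $\vartheta$. Hence, for a large fixed $k_1$,
\[
\|\partial_z^l\cE(0)\|_{H^{-k_1}}\leq C\eta\ \text{ for }l<L,\qquad\eta:=|B|\,\varepsilon^{2A-L-m}.
\]
The symbol of $Ru(z)-\cE(z)$ has the Taylor expansion
\begin{equation}\label{eq:alpha}
\sum_{j,l}\alpha_{jl}\lambda^jz^l=\Bigl(\sum B_{il}\,z^l(\partial_1+\lambda\xi_1)^id+\sum B'_{\beta l}\,z^l\sym\partial^\beta E\Bigr)_{y+ze}.
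\end{equation}

Apply Lemma~\ref{lem:compact} at $y$, with order $m+L$, to each $u_l$. Fix $k>k_0$ so large that all $u_l$ lie in $\cH^{-k}$. For each fixed $j$ and each $l<L$ we obtain
\begin{equation}\label{eq:apriori}
\|\mathbf u\|_{-k_0}+\|\alpha_{jl}\|_{H^{-k_1}}\leq C\bigl(\|\mathbf u\|_{-k}+\eta\bigr).
\end{equation}
For $j\leq0$, the bound on $\alpha_{jl}$ follows from the continuity of $S$. For $j\geq1$, it follows by taking moments of \eqref{eq:approx} as in Lemma~\ref{lem:compact} and differentiating in $z$.

\step{Step 3: the error is negligible.}
We claim that, for every sequence of nonzero coefficients $(B,B')$,
\begin{equation}\label{eq:claim}
\mathbf u\neq0\ \text{ along the ultrafilter},\qquad\eta/\|\mathbf u\|_{-k}\to0 .
\end{equation}
Normalize $|B|+|B'|=1$. For a sequence $\rho$ that is bounded in $\mathbb C$ or in $C^\infty(\Gamma)$, put
\[
v(\rho)=\lim\frac{\log\|\rho\|_{C^0}}{\log\varepsilon}\in[0,\infty].
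\]
By interpolation with the bounded higher norms, every $C^i$ norm and every Sobolev norm gives the same value. Also $v(\rho+\rho')\geq\min(v(\rho),v(\rho'))$. All coefficients in \eqref{eq:alpha} are such bounded sequences.

Give a term $\rho\lambda^jz^l$ the \emph{weight} $v(\rho)-2j+l$. By \eqref{eq:scale}, all terms of $d(y+ze)$ have weight at least $A$, and some term with $l=0$ has weight exactly $A$. Put
\[
\varpi_1=A+\min_{i,l}\bigl(v(B_{il})-2i+l\bigr),\qquad\varpi_2=\min_{\beta,l}\bigl(v(B'_{\beta l})-2|\beta|+l\bigr).
\]
By the normalization, $\varpi=\min(\varpi_1,\varpi_2)$ is finite.

Multiplication by $\lambda\xi_1(y,\cdot)$ lowers weights by at most two. The operators $\partial_z$ and $\lambda\bigl(\xi_1(y+ze,\cdot)-\xi_1(y,\cdot)\bigr)$ lower them by at most one. Together with \eqref{eq:symE}, this shows that \eqref{eq:alpha} equals
\begin{equation}\label{eq:frozen}
\sum B_{il}\,z^l(\lambda\xi_1)^i\,d(y+ze)+\sum B'_{\beta l}\,z^l\,b\,\xi^\beta\lambda^{|\beta|}
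\end{equation}
up to terms of weight at least $\varpi+1$. Here $b$ and $\xi$ are evaluated at $y$. We show that some term $\alpha_{jl}\lambda^jz^l$ with $l<L$ has weight at most $\varpi$.

If $\varpi_2<\varpi_1$, the first sum in \eqref{eq:frozen} has weight greater than $\varpi$. The assertion then follows because the functions $b\,\xi^\beta$ of a fixed degree are uniformly independent.

Suppose that $\varpi_1\leq\varpi_2$. Among the pairs $(i,l)$ that attain $\varpi_1$, take the least $l=l_*$ and then the greatest $i=i_*$. Let $j_*$ be the greatest $j$ with $v(d_{j0})=A+2j$. Consider the products $B_{il}\,\xi_1^i\,d_{j,l_*-l}$ that contribute to $\lambda^{i_*+j_*}z^{l_*}$. If $l<l_*$, or if $l=l_*$ and $i>i_*$, the pair $(i,l)$ does not attain $\varpi_1$. If $l=l_*$ and $i<i_*$, then $j>j_*$. In all these cases the weight exceeds $\varpi$. Therefore
\[
\alpha_{i_*+j_*,\,l_*}=B_{i_*l_*}\,\xi_1^{i_*}d_{j_*0}+\pi+\rho,
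\]
where $\pi\in\cP_{i_*+j_*}(y)$ and $v(\rho)>v(B_{i_*l_*})+v(d_{j_*0})$. By \eqref{eq:transversal} and Lemma~\ref{lem:division},
\[
|B_{i_*l_*}|\,\|d_{j_*0}\|_{C^0}\leq C\bigl(\|\alpha_{i_*+j_*,\,l_*}\|_{C^{i_*}}+\|\rho\|_{C^{i_*}}\bigr).
\]
So this term has weight at most $\varpi$.

In both cases we have found $j\leq m+1$ and $l<L$ such that $v(\alpha_{jl})$ is finite and
\[
v(\alpha_{jl})\leq\varpi+2m+2\leq v(|B|)+A+L+2m+2 .
\]
On the other hand, $v(\eta)=v(|B|)+2A-L-m$. By the choice of $A$, this gives $v(\eta)>v(\alpha_{jl})$, also when $v(|B|)=\infty$. Thus $\eta=o(\|\alpha_{jl}\|_{H^{-k_1}})$, and \eqref{eq:apriori} proves \eqref{eq:claim}.

\step{Step 4: passage to the limit.}
By \eqref{eq:claim}, the linear map $(B,B')\mapsto\mathbf u$ is injective along the ultrafilter. Choose an orthonormal basis of its image in $(\cH^{-k})^L$. For each basis vector we have $\eta\to0$. By \eqref{eq:apriori}, the basis vectors are bounded in $(\cH^{-k_0})^L$. By compactness they converge to an orthonormal system of $(q+m+1)L$ vectors.

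The components of each limit vanish in $\cO\setminus J_1(y_0)$. They are annihilated by every $\cQ_x$, by continuity on the spaces \eqref{eq:Ox}. So they lie in $\cN^*$. By \eqref{eq:approx}, the first $L$ Taylor coefficients of $\tau^{m+1}\bigl(Ru(z)-H(\tau)Su(z)\bigr)$ tend to zero as distributions. They therefore vanish for the limit, which is condition \eqref{eq:FL}. The whole orthonormal system lies in $\cF_L$.
\end{proof}

\subsection{Vanishing of the defect}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
For large $L$, the bounds in Lemmas~\ref{lem:upper} and~\ref{lem:lower} are incompatible. Hence $d_j=0$ for all $j\geq-m$ in some neighborhood $Y$ of $y_0$. In particular $\vartheta=0$ there. So $\Phi(y)$ is the twin of $y$, and $\cE_y=0$. By \eqref{eq:samecone}, the function $D_y$ and all its $y$-derivatives belong to $\cN_y$ for $y\in Y$.

Suppose that $d$ does not vanish in $Y$. Let $k>m$ be the least index such that $d_{-k}$ is nonzero somewhere, say at $y$. For $0\leq i\leq k$, the symbol of $\partial_1^iD_y$ begins with the nonzero term $\xi_1^id_{-k}\lambda^{i-k}$. These are $k+1$ independent elements of $\cN_y^0$, contrary to \eqref{eq:m}.

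Thus $d=0$ in $Y$, which means that $SD_y$ is flat at $\tau=0$. So $RD_y=H(\tau)SD_y$ is smooth in $(y,s,\omega)$. Applying \eqref{eq:elliptic} to all $y$-derivatives shows that $D_y$ is smooth on $\hM_1\times Y$. Hence $y_0\in W$.
\end{proof}

\begin{proposition}\label{prop:slab}
Under \textup{(H)}, the relations \eqref{eq:gauge} hold near $M_1\cap\{T_2\leq t\leq T_3\}$. The twin map $\Phi$ is a diffeomorphism onto its image there.
\end{proposition}

\begin{proof}
Let $t_*\in[T_2,T_3]$. For small $r'>0$, the connected slice $\{t=t_*,\ r<r'\}$ lies in $\cV_1$, and its part with $r>0$ lies in $W$. If the slice were not contained in $W$, some coordinate ball in its matched part would have an unmatched boundary point. This contradicts Proposition~\ref{prop:local}.

Lemma~\ref{lem:matched} now gives the first line of \eqref{eq:gauge}. The boundary conditions follow by continuity from $\cO$. Finally, $\Phi$ is injective and maps $M_1$ into $M_2$, by Lemma~\ref{lem:twins}.
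\end{proof}

\section{Recovery of the operator and consequences}\label{sec:end}

It remains to verify (H), to join the slabs, and to examine the gauge.

\subsection{Simplicity is determined by the data}

\begin{lemma}\label{lem:simple}
If $(M_1,g_1)$ is simple and $\Lambda_{P_1}=\Lambda_{P_2}$, then $(M_2,g_2)$ is simple.
\end{lemma}

\begin{proof}
Condition (S1) follows from Lemma~\ref{lem:jets}. The extension in Section~\ref{subsec:extension} and Lemma~\ref{lem:green} did not use simplicity of $g_2$. They are available on arbitrarily long intervals.

Consider the future null directions over $M_2$ whose geodesics leave $M_2$ at both ends. This set is open, and it contains the directions tangent to $\Sigma$. Take a convergent sequence in it. By Lemma~\ref{lem:green}, the corresponding geodesics have the same endpoints as $g_1$-null geodesics, and the latter meet a fixed compact time slab. By (S1), (S2) and compactness, these endpoints stay in a compact set. Hence the limiting geodesic also leaves $M_2$ at both ends, and the set is closed. The bundle of future null directions is connected because $n\geq2$. This proves (S2).

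Suppose that (S3) fails along a $g_2$-null geodesic. Continue it backward to a point $\mu_\omega(s)$ and forward to an exterior point $x$ with $r<r_0$. These two points are joined by a timelike curve \cite[Chapter~10]{ON}, so $\psi_2(x,\omega)>s$. They also lie on one $g_1$-null geodesic. By Lemma~\ref{lem:cones}(a) for $g_1$, we get $\psi_1(x,\omega)=s$. This contradicts $\psi_1=\psi_2$ in the collar.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:finite}]
In Theorem~\ref{thm:finite}, every $[T_2,T_3]\subset(2\ell,T-2\ell)$ can be completed to six times in $(0,T)$ that satisfy (H). In Theorem~\ref{thm:main}, suppose that the maps agree. Both cylinders are then simple by Lemma~\ref{lem:simple}. The null geodesics crossing a given slice leave within a bounded time, so every compact interval can be completed in this way. Proposition~\ref{prop:slab} gives \eqref{eq:gauge} on slabs that exhaust the required region.

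The maps on different slabs are compatible. For an interior point $y$, the point $\Phi(y)$ is the unique common point of the $g_2$-null geodesics that enter through $\Sigma$ with the same data as the $g_1$-null geodesics through $y$. This description does not depend on the extension. The function $\kappa$ is then fixed by the metrics. The function $w$ is fixed by the first-order terms and by $w|_\Sigma=1$. This proves Theorem~\ref{thm:finite}.

In Theorem~\ref{thm:main}, the same construction with the indices exchanged gives an inverse of $\Phi$. So $\Phi$ maps $M_1$ onto $M_2$. The converse implication was noted after \eqref{eq:gauge}.
\end{proof}

\subsection{Metrics, potentials and wave speeds}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(i) Extend $g_1$ as in Section~\ref{subsec:extension} over a long interval. An element of $\mathcal I$, continued by zero, is a solution that vanishes in the exterior. It is determined by its restriction to that interval, by uniqueness for the Dirichlet problem. The first paragraph of the proof of Proposition~\ref{prop:transfer} therefore gives $\dim\mathcal I<\infty$.

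With $w_0=\kappa^{(n-1)/2}$, one has
\[
\Box_{\kappa^2g_1}u=\kappa^{-2}w_0^{-1}\bigl(\Box_{g_1}(w_0u)-u\,\Box_{g_1}w_0\bigr).
\]
Compare this with \eqref{eq:gauge}. The first-order terms give $\mathrm dw/w=\mathrm dw_0/w_0$, so $w=w_0$. The terms of order zero give $\Box_{g_1}w=0$. Thus $v=w-1\in\mathcal I$ and $\kappa^2=(1+v)^{4/(n-1)}$. The same formula proves the converse.

(ii) Now $\Phi$ is a conformal map of $(M_1,g_1)$ to itself, and its differential is the identity along $\Sigma$. By (S2), it maps each maximal null geodesic to itself. By (S3), it fixes every interior point. Hence $\Phi=\operatorname{Id}$, $\kappa=1$ and $P_2=w^{-1}P_1w$. If $X_1=X_2$, then $\mathrm dw=0$, so $w=1$.

(iii) The time slices of $g_j=-c_j^2\mathrm dt^2+h_j$ are totally geodesic. So $Y=\Phi(\{t_*\}\times N_1)$ is totally umbilic in $(M_2,g_2)$. Write its second fundamental form as $\varrho$ times the induced metric, and let $\mathbf n$ be its future unit normal. The hypersurfaces $Y$ and $Y'=\{t_*\}\times N_2$ have the same boundary and are tangent along it. Their second fundamental forms agree on vectors tangent to that boundary. Hence $\varrho=0$ there.

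Along a unit-speed geodesic $\gamma$ of a totally umbilic spacelike hypersurface, the Gauss, Weingarten and Codazzi equations give
\[
\nabla_{\dot\gamma}\dot\gamma=\varrho\,\mathbf n,\qquad\nabla_{\dot\gamma}\mathbf n=\varrho\,\dot\gamma,\qquad(n-1)\dot\varrho=-\operatorname{Ric}(\mathbf n,\dot\gamma).
\]
This is a closed system of ordinary differential equations. Every point of $Y$ lies on a geodesic of $Y$ normal to $\partial Y$, and its initial data agree with those for $Y'$. Thus $Y\subset Y'$. Being open and closed in $Y'$, it equals $Y'$.

So $\Phi$ preserves $t$. Being conformal, it also preserves the orthogonal trajectories of the slices, and therefore $\Phi(t,x)=(t,\Psi(x))$. Then $\Psi^*h_2=\kappa^2h_1$, so $\kappa$ is independent of $t$, and $c_2\circ\Phi=\kappa c_1$. Consequently,
\[
w^{-1}P_1w=\kappa^2\Phi^*P_2=P_1-(n-2)\langle\nabla\log\kappa,\nabla\,\cdot\,\rangle_{h_1}.
\]
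The first-order terms give $w=\kappa^{(n-2)/2}$, and the terms of order zero give $\Delta_{h_1}w=0$. Since $w=1$ on $\Gamma$, the maximum principle yields $w=1$. For $n\geq3$ this means $\kappa=1$. The argument applies without change on the interval in Theorem~\ref{thm:finite}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFO1} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem under curvature bounds}, Invent. Math. 229 (2022), 87--138.

\bibitem{AFO2} S. Alexakis, A. Feizmohammadi and L. Oksanen, \emph{Lorentzian Calder\'on problem near the Minkowski geometry}, arXiv:2112.01663.

\bibitem{Ali} S. Alinhac, \emph{Non-unicit\'e du probl\`eme de Cauchy}, Ann. of Math. 117 (1983), 77--108.

\bibitem{AB} S. Alinhac and M. S. Baouendi, \emph{A non uniqueness result for operators of principal type}, Math. Z. 220 (1995), 561--568.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992), 1024--1065.

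\bibitem{BEE} J. K. Beem, P. E. Ehrlich and K. L. Easley, \emph{Global Lorentzian Geometry}, 2nd ed., Marcel Dekker, 1996.

\bibitem{Bel} M. I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR 297 (1987), 524--527.

\bibitem{BK} M. I. Belishev and Y. V. Kurylev, \emph{To the reconstruction of a Riemannian manifold via its spectral data (BC-method)}, Comm. Partial Differential Equations 17 (1992), 767--804.

\bibitem{Bey} G. Beylkin, \emph{The inversion problem and applications of the generalized Radon transform}, Comm. Pure Appl. Math. 37 (1984), 579--599.

\bibitem{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, \emph{Global recovery of Lorentzian principal geometry from the hyperbolic Dirichlet-to-Neumann map}, arXiv:2608.29332.

\bibitem{DH} J. J. Duistermaat and L. H\"ormander, \emph{Fourier integral operators. II}, Acta Math. 128 (1972), 183--269.

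\bibitem{Esk} G. Eskin, \emph{Inverse problems for general second order hyperbolic equations with time-dependent coefficients}, Bull. Math. Sci. 7 (2017), 247--307.

\bibitem{FIKO} A. Feizmohammadi, J. Ilmavirta, Y. Kian and L. Oksanen, \emph{Recovery of time-dependent coefficients from boundary data for hyperbolic equations}, J. Spectr. Theory 11 (2021), 1107--1143.

\bibitem{FO} S. Filippas and L. Oksanen, \emph{Stability for a formally determined Lorentzian inverse problem}, arXiv:2610.10413.

\bibitem{GO} S. Gomes and L. Oksanen, \emph{The Lorentzian Calder\'on problem on vector bundles}, arXiv:2512.19601.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III, IV}, Springer, 1985.

\bibitem{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, \emph{Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations}, Invent. Math. 212 (2018), 781--857.

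\bibitem{LU} J. M. Lee and G. Uhlmann, \emph{Determining anisotropic real-analytic conductivities by boundary measurements}, Comm. Pure Appl. Math. 42 (1989), 1097--1112.

\bibitem{New} R. G. Newton, \emph{Inverse scattering. II. Three dimensions}, J. Math. Phys. 21 (1980), 1698--1715.

\bibitem{ORS1} L. Oksanen, Rakesh and M. Salo, \emph{Rigidity in the Lorentzian Calder\'on problem with formally determined data}, arXiv:2409.18604.

\bibitem{ORS2} L. Oksanen, Rakesh and M. Salo, \emph{Semiglobal uniqueness for the Lorentzian Calder\'on problem}, arXiv:2608.13116.

\bibitem{OS} L. Oksanen and M. Sarkkinen, \emph{Counterexamples to the Lorentzian Calder\'on problem}, arXiv:2604.20320.

\bibitem{ON} B. O'Neill, \emph{Semi-Riemannian Geometry}, Academic Press, 1983.

\bibitem{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, \url{https://github.com/openai/math}.

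\bibitem{RCD} J. H. Rose, M. Cheney and B. DeFacio, \emph{The connection between time- and frequency-domain three-dimensional inverse scattering methods}, J. Math. Phys. 25 (1984), 2995--3000.

\bibitem{SU} P. Stefanov and G. Uhlmann, \emph{Linearizing non-linear inverse problems and an application to inverse backscattering}, J. Funct. Anal. 256 (2009), 2842--2866.

\bibitem{SY} P. Stefanov and Y. Yang, \emph{The inverse problem for the Dirichlet-to-Neumann map on Lorentzian manifolds}, Anal. PDE 11 (2018), 1381--1414.

\bibitem{Tat} D. Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations 20 (1995), 855--884.

\end{thebibliography}

\end{document}
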